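\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=3.2cm,right=3.2cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

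\title[Equilibrium solutions of fluctuating hydrodynamics]{Non-unique Equilibrium Solutions for the Landau--Lifshitz--Navier--Stokes and Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global, probabilistically strong, stationary solutions of
\[
\dif u+\dv(u\otimes u)\dif t+\nabla p\,\dif t=-\nu(-\Delta)^\theta u\,\dif t+\sqrt{2\nu}\,(-\Delta)^{\theta/2}\dif B_t,\qquad \dv u=0,
\]
on $\T^d$ whose law at every time is spatial white noise. Here $d\geq2$, $\nu\geq0$ and $0\leq\theta\leq d/2$. This includes the Landau--Lifshitz--Navier--Stokes equations, which are critical for $d=2$ and supercritical for $d\geq3$, and the Euler equations. There is no cut-off and no weak coupling. The nonlinear term is the limit of its regularizations and does not depend on the regularization. We obtain infinitely many such solutions. All are Markov, and for $\nu>0$ they mix exponentially. The proof is a stochastic convex integration scheme in which every step preserves white noise exactly.
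\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the following system on $\T^d=(\R/2\pi\Z)^d$, $d\geq 2$:
\begin{equation}\label{eq:main}
\begin{aligned}
\dif u+\dv(u\otimes u)\dif t+\nabla p\,\dif t&=-\nu(-\Delta)^\theta u\,\dif t+\sqrt{2\nu}\,(-\Delta)^{\theta/2}\dif B_t,\\
\dv u&=0.
\end{aligned}
\end{equation}
The process $B$ is a cylindrical Wiener process on the space $H$ of mean-zero, divergence-free $L^2$ vector fields, and $\nu,\theta\geq0$. For $\theta=1$ and $\nu>0$ these are the Landau--Lifshitz--Navier--Stokes equations, which describe a fluid with thermal fluctuations \cite{LL59}. For $\nu=0$ they are the Euler equations. In all cases the formal equilibrium is the white noise measure $\mu$ on $H$, that is, the Gibbs measure of the kinetic energy \cite{Lee52}. The basic question is whether \eqref{eq:main} has a solution in this equilibrium.

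The difficulty is that white noise has regularity below $-d/2$. If it is truncated at frequency $R$, each nonzero Fourier coefficient of $u\otimes u$ has variance of order $R^d$, and subtracting a constant does not help. For $\theta=1$ the equation is scaling critical when $d=2$ and supercritical when $d\geq3$. Regularity structures \cite{Hai14} and paracontrolled calculus \cite{GIP15} therefore do not apply. The classical two-dimensional results \cite{AC90,DPD02,Fla18} concern the enstrophy measure, which is one derivative smoother than $\mu$.

Strong dissipation improves the situation, because it decorrelates the high modes so quickly that the nonlinearity makes sense after integration in time. This is the basis of the theory of energy solutions \cite{GJ13,GJ14,GP18}. For \eqref{eq:main} with $\nu>0$ and $\theta>d/2$, it gives existence and uniqueness of martingale solutions, as shown by Gubinelli and Turra \cite{GT20} for $d=2$ and by Jin and Perkowski \cite{JP24} for $d\geq3$. At $\theta=d/2$ the estimate that defines the nonlinear term diverges. The physical equation is consequently studied with a cut-off \cite{BGME22}, or with a coupling constant that vanishes as the cut-off is removed \cite{CK24,JP24,KRYZ25}. We know of no earlier construction of solutions without a cut-off for $\theta=1$, $\nu>0$. Nor do we know of one with white noise marginals for any $\theta\leq d/2$, or for the Euler equations.

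Convex integration \cite{DLS09,BV19} offers another way to solve singular equations; see \cite{DY26} for a survey. It gives global solutions of the three-dimensional Navier--Stokes equations with space-time white noise \cite{HZZ23}, and it reaches the supercritical regime for the surface quasi-geostrophic equation \cite{HLZZ23}. L\"u and Zhu \cite{LZ24} used it to construct stationary solutions of the two-dimensional Navier--Stokes equations with the noise $(-\Delta)^{\mathfrak a/2}\dif B$, $\mathfrak a<\frac13$. Thermal noise corresponds to $\mathfrak a=1$. In these works the solution is a Gaussian field plus a correction, and the correction is not designed to preserve any measure. The stationary laws in \cite{HLZZ23,LZ24} are in fact shown to differ from the natural Gaussian one.

Here we answer the existence question in the whole remaining range $\theta\leq d/2$, and for the Euler equations. We also show that uniqueness fails throughout this range.

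\subsection{Main result}
Let $A=(-\Delta)^\theta$ and $N(u)=-\mathbb P_{\rm H}\dv(u\otimes u)$, where $\mathbb P_{\rm H}$ is the Helmholtz projection. An \emph{approximate identity} is a family $(\chi_\eps)_{\eps>0}$ of Fourier multipliers which preserve real-valuedness and whose symbols are rapidly decreasing, bounded uniformly in $\eps$, and converge pointwise to $1$ as $\eps\to0$. Mollifiers and sharp Galerkin projections are examples.

\begin{definition}\label{def:sol}
Let $B$ be a cylindrical Wiener process with respect to a given filtration. An adapted process $u$ is a weak solution of \eqref{eq:main} if, for some $s>0$, it has paths in $C([0,\infty);H^{-s})$ and there is a process $\cN$ with the following properties.

(1) For every approximate identity and every $T>0$,
\[
\int_0^\cdot N(\chi_\eps u(r))\,\dif r\to\cN\quad\text{in probability in }C([0,T];H^{-s}).
\]

(2) Almost surely, for all $t\geq0$,
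\[
u(t)=u(0)+\cN(t)-\nu\int_0^tAu(r)\,\dif r+\sqrt{2\nu}\,A^{1/2}B(t).
\]
\end{definition}

This is how the nonlinear term is defined for energy solutions. If $u$ is locally square integrable in space and time, then (1) holds automatically and we recover the usual weak formulation. We write $S_rB=B(r+\cdot)-B(r)$.

\begin{theorem}\label{thm:main}
Let $d\geq2$, $\nu\geq0$ and $0\leq\theta\leq d/2$. Let $u_0$ have law $\mu$ and be independent of $B$. Then \eqref{eq:main} has infinitely many weak solutions $u$ with $u(0)=u_0$ and pairwise different laws. Each of them has the following properties.

(1) \emph{Equilibrium.} The law of $u(t)$ is $\mu$ for every $t$, and the law of $(u(r+\cdot),S_rB)$ does not depend on $r$. For all $\kappa>0$ and $p<\infty$,
\[
\sup_{r\geq0}\E\sup_{t\in[r,r+1]}\|u(t)\|_{H^{-d/2-\kappa}}^p<\infty .
\]

(2) \emph{Absolute convergence.} For every $k\in\Z^d\setminus\{0\}$, $a<1$ and $T>0$, the series
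\[
\sum_{l+m=k}\int_0^t\hat u(r,l)\otimes\hat u(r,m)\,\dif r
\]
converges absolutely in $C^a([0,T])$, almost surely.

(3) \emph{Flow property and mixing.} We have $u(t)=\Phi_t(u_0,B)$, where $\Phi_t$ is a measurable function of $u_0$ and $B|_{[0,t]}$. For all $r,t\geq0$, almost surely $u(r+t)=\Phi_t(u(r),S_rB)$. Hence $u$ is a Markov process, and its semigroup satisfies
\[
\|P_tf-\mu(f)\|_{L^2(\mu)}\leq e^{-\nu t}\|f-\mu(f)\|_{L^2(\mu)}.
\]
For $\nu=0$ the maps $\Phi_t$ do not depend on $B$, and they form a semiflow for the Euler equations which preserves $\mu$.

(4) \emph{Time reversal.} For each $T>0$, the process $t\mapsto-u(T-t)$ is a weak solution on $[0,T]$ in its own filtration. For $\nu>0$ it is driven by another cylindrical Wiener process.
\end{theorem}

The same maps solve the equation for any finite-energy flow perturbed by thermal noise. We write $\Ent$ for relative entropy.

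\begin{corollary}\label{cor:data}
If $v_0\in H$, then $v(t)=\Phi_t(v_0+u_0,B)$ is a weak solution of \eqref{eq:main}, and
\[
\Ent(\mathrm{Law}(v(t))\,|\,\mu)\leq\tfrac12e^{-2\nu t}\|v_0\|_{L^2}^2 .
\]
\end{corollary}

\begin{remark}
(i) By (2), every Fourier coefficient of $\cN$ has zero quadratic variation. Together with (1) and (4), this gives the properties that define energy solutions in \cite{GJ13,GP18}, with trigonometric polynomials as test functions. We do not claim zero quadratic variation for all smooth test functions.

(ii) Theorem \ref{thm:limit} below shows more. Every Galerkin truncation of \eqref{eq:main} is approximated on its own modes, to any accuracy and on any finite time interval, by one of our solutions. Conversely, we do not claim that these solutions are limits of the plain Galerkin truncations.

(iii) The rescaling $u\mapsto\sqrt\tau\,u(\sqrt\tau\,\cdot)$, with a change of $\nu$, gives the result at every temperature $\tau>0$.
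\end{remark}

Following \cite{LZ24}, we seek stationary solutions by convex integration in moment norms. The two schemes also share a feature: one may add a linear term to the equation of the rough part in order to control it, provided that the scheme removes this term again. In \cite{LZ24} the added term is a damping; see also \cite{HLZZ23}. We add instead a fast rotation of the Fourier coefficients. A rotation preserves $\mu$, and it averages out the nonlinearity.

The rotation plays the role of the Reynolds stress. To remove it we cannot add a velocity perturbation, since that would destroy the law $\mu$. We use the thermal fluctuations that are already present at higher frequencies. Suppose that two modes with wave vectors $l$ and $k-l$ rotate very fast in opposite directions, with a mismatch $\Omega$ between their speeds. Their product then acts on the mode $k$ as a rotation of speed about $|k|^2/\Omega$. This holds as long as $\Omega$ is much larger than $|l|^2$ and the damping rate $|l|^{2\theta}$. We may take $\Omega$ to be a large multiple of $|l|^d$ when $\theta\leq d/2$. Since $\sum|l|^{-d}=\infty$, finitely many such pairs produce any prescribed speed. The artificial rotation has thus moved to higher frequencies, and we iterate.

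Replacing a force by a more oscillatory one goes back to Shnirelman \cite{Shn97}, and a related device is used in control theory \cite{AS05}. Flexible solutions whose nonlinearity is defined through frequency decompositions appear in \cite{Chr05,ABGN25}. Our corrector computation is second order averaging, of the kind that yields the eddy viscosity in \cite{CGT24,KRYZ25}. The new point is to combine these ideas in an iteration that preserves the Gibbs measure.

\medskip
\noindent{\bf Organization of the paper.}
Section \ref{sec:pre} fixes the notation, and Section \ref{sec:gal} introduces the approximating systems. Section \ref{sec:con} states the iterative proposition and passes to the limit. That proposition is proved in Section \ref{sec:it}, and Theorem \ref{thm:main} in Section \ref{sec:proof}. The appendices contain the building blocks and a maximal inequality.

\section{Preliminaries}\label{sec:pre}

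From now on $d\geq2$, $\nu\geq0$ and $\theta\in[0,d/2]$ are fixed.

\subsection{Function spaces}
The torus carries its normalized measure, and $\Z^d_0=\Z^d\setminus\{0\}$. The space $H^s$ consists of the real, mean-zero, divergence-free distributions $u=\sum_k\hat u(k)e^{ik\cdot x}$ with $\|u\|_{H^s}^2=\sum_k|k|^{2s}|\hat u(k)|^2<\infty$. Thus $H=H^0$. For a finite symmetric set $\Lambda\subset\Z^d_0$, we let $\Pi_\Lambda$ be the projection onto the wave vectors in $\Lambda$. We write $|\cdot|$ for the $L^2$ norm on $\Pi_\Lambda H$.

\subsection{Modes and interaction coefficients}
A \emph{frame} at $k\in\Z^d_0$ is an orthonormal basis of $k^\perp\subset\R^d$. We always use the same frame at $k$ and $-k$. A \emph{mode} is a pair $\alpha=(k_\alpha,e_\alpha)$, where $e_\alpha$ belongs to the frame at $k_\alpha$. We set
\[
\bar\alpha=(-k_\alpha,e_\alpha),\qquad u_\alpha=\hat u(k_\alpha)\cdot e_\alpha,\qquad\gamma_\alpha=\nu|k_\alpha|^{2\theta}.
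\]
Then $u_{\bar\alpha}=\overline{u_\alpha}$ and $\gamma_\alpha\leq\nu|k_\alpha|^d$. The set of modes with wave vector in $\Lambda$ is denoted by $\cM(\Lambda)$.

For an unordered pair of modes $\pi=\{\beta,\beta'\}$, possibly equal, put $k_\pi=k_\beta+k_{\beta'}$ and $u_\pi=u_\beta u_{\beta'}$. If $k_\pi=k_\alpha$, define
\[
c(\alpha;\pi)=c(\alpha;\beta,\beta')=(k_\alpha\cdot e_\beta)(e_{\beta'}\cdot e_\alpha)+(k_\alpha\cdot e_{\beta'})(e_\beta\cdot e_\alpha).
\]
Otherwise put $c(\alpha;\pi)=0$. This coefficient is real and vanishes when $\beta=\beta'$. For smooth $u$,
\begin{equation}\label{eq:N}
N(u)_\alpha=-i\sum_\pi c(\alpha;\pi)u_\pi,\qquad |c(\alpha;\pi)|\leq2|k_\alpha|.
\end{equation}
We shall use energy conservation within a single triad:
\begin{equation}\label{eq:triad}
c(\beta;\alpha,\bar\beta')+c(\beta';\alpha,\bar\beta)=c(\alpha;\beta,\beta')\qquad\text{if }k_\alpha=k_\beta+k_{\beta'}.
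\end{equation}
Indeed, the left side equals
\[
(k_\alpha\cdot e_\alpha)(e_\beta\cdot e_{\beta'})+(k_\beta\cdot e_{\beta'})(e_\alpha\cdot e_\beta)+(k_{\beta'}\cdot e_\beta)(e_\alpha\cdot e_{\beta'}),
\]
and $k_\alpha\cdot e_\alpha=0$, $k_\beta\cdot e_{\beta'}=k_\alpha\cdot e_{\beta'}$, $k_{\beta'}\cdot e_\beta=k_\alpha\cdot e_\beta$.

\subsection{Probabilistic elements}
The measure $\mu$ is concentrated on $H^{-s}$ for every $s>d/2$. Whatever the frames, the $u_\alpha$ are standard complex Gaussian variables under $\mu$, independent apart from the relation $u_{\bar\alpha}=\overline{u_\alpha}$. Likewise the $B_\alpha$ are complex Brownian motions with $\E|B_\alpha(t)|^2=t$.

By Gaussian hypercontractivity \cite[Chapter 5]{Jan97}, a polynomial $F$ of degree at most $n$ in any number of these variables satisfies
\begin{equation}\label{eq:hyper}
\|F\|_{L^p(\mu)}\leq C_{p,n}\|F\|_{L^2(\mu)},\qquad 2\leq p<\infty.
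\end{equation}
For a continuous process $X$ and a pair $\pi$ we write
\[
\|X\|_{p,T}=\Big(\E\sup_{t\leq T}|X(t)|^p\Big)^{1/p},\qquad I_\pi[u](t)=\int_0^tu_\pi(r)\,\dif r .
\]

\section{Approximating systems and their estimates}\label{sec:gal}

A \emph{system} $(\Lambda,\omega)$ consists of a finite symmetric set $\Lambda\subset\Z^d_0$, frames on $\Lambda$, and real numbers $\omega_\alpha$, $\alpha\in\cM(\Lambda)$, with $\omega_{\bar\alpha}=-\omega_\alpha$. Let $J_\omega$ be the operator that multiplies $u_\alpha$ by $i\omega_\alpha$ for $\alpha\in\cM(\Lambda)$ and vanishes on the wave vectors outside $\Lambda$. Put $N^\Lambda(u)=\Pi_\Lambda N(\Pi_\Lambda u)$. The \emph{solution of the system} is the process defined by
\begin{equation}\label{eq:sys}
\dif u=\big(N^\Lambda(u)+J_\omega u-\nu Au\big)\dif t+\sqrt{2\nu}\,A^{1/2}\dif B,\qquad u(0)=u_0 .
\end{equation}
This is a finite-dimensional equation on $\Pi_\Lambda H$ together with independent Ornstein--Uhlenbeck processes outside $\Lambda$. All systems use the same $u_0$ and $B$. The following facts are classical.

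\begin{lemma}\label{lem:sys}
Equation \eqref{eq:sys} has a unique global strong solution for every initial condition, and the solution map is a cocycle. Moreover:

(1) The measure $\mu$ is invariant. The semigroup contracts mean-zero functions in $L^2(\mu)$ by $e^{-\nu t}$, and it contracts $\Ent(\cdot\,|\,\mu)$ by $e^{-2\nu t}$.

(2) On $[0,T]$, the process $-u(T-\cdot)$ has the same law as the solution of the system $(\Lambda,-\omega)$.

(3) For all $p\geq2$ and $T\geq1$, the norm $\|\Pi_\Lambda u\|_{p,T}$ is bounded independently of $\omega$.
\end{lemma}

\begin{proof}
The vector field $b=N^\Lambda+J_\omega$ on $\Pi_\Lambda H$ satisfies $\langle b(x),x\rangle=0$. Hence $b$ does not appear in It\^o's formula for $|\Pi_\Lambda u|^2$, and there is no explosion. The field $b$ is also divergence free, because $J_\omega$ is antisymmetric and $N^\Lambda(u)_\alpha$ does not contain the variable $u_\alpha$. Its flow therefore preserves $\mu$.

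The Ornstein--Uhlenbeck semigroup is symmetric in $L^2(\mu)$ and has the contraction properties in (1). These follow from the Gaussian Poincar\'e and logarithmic Sobolev inequalities, since $\gamma_\alpha\geq\nu$. Now alternate the flow of $b$ and the Ornstein--Uhlenbeck dynamics on time steps of length $h$. As $h\to0$ this scheme converges in probability to the solution, since the noise is additive, $b$ is locally Lipschitz and the solution does not explode. This proves (1), using lower semicontinuity for the entropy. It also shows that the adjoint semigroup has drift $-b$ in place of $b$. As $N^\Lambda$ is even and $J_\omega$ is odd, (2) follows.

For (3), apply Lemma \ref{lem:max} with $\lambda=1$ to $|\Pi_\Lambda u|^2$.
\end{proof}

Invariance of $\mu$ gives a stability estimate with a deterministic constant.

\begin{lemma}\label{lem:stab}
Let $u$ be the solution of $(\Lambda,\omega)$. Let $Y$ be a continuous process in $\Pi_\Lambda H$ such that $Y(t)$ has the law of $\Pi_\Lambda u_0$ for all $t$, and
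\[
Y(t)=\Pi_\Lambda u_0+\int_0^t\big(N^\Lambda(Y)+J_\omega Y-\nu AY\big)\dif r+\sqrt{2\nu}\,A^{1/2}\Pi_\Lambda B(t)+\cE(t).
\]
Then $\|Y-\Pi_\Lambda u\|_{p,T}\leq C\|\cE\|_{2p,T}$, where $C$ depends only on $d,\nu,\Lambda,\omega,p,T$.
\end{lemma}

\begin{proof}
Put $X=\Pi_\Lambda u$. The drift is quadratic, so Gronwall's lemma gives
\[
\sup_{t\leq T}|Y-X|\leq\sup_{t\leq T}|\cE|\,\exp\Big(C\int_0^T(1+|X|+|Y|)\,\dif r\Big).
\]
Both processes have Gaussian marginals. By Jensen's inequality in time, the exponential is bounded in $L^{2p}$ by a constant of the stated kind. H\"older's inequality concludes the proof.
\end{proof}

\section{Analytic construction}\label{sec:con}

The iteration passes from a system $(\Lambda,\omega)$ to a larger system $(\Lambda',\omega')$. We call the modes in $\cM(\Lambda)$ \emph{old} and the other modes in $\cM(\Lambda')$ \emph{new}. Only new modes rotate in the new system.

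To each old mode $\alpha$ we shall attach a finite set $\cP_\alpha$ of pairs of new modes, called \emph{tuned} pairs, with weights $w_\pi>0$. These satisfy
\begin{equation}\label{eq:tuned}
\begin{gathered}
k_\pi=k_\alpha\quad\text{and}\quad c(\tilde\alpha;\pi)=0\ \text{ for all }\tilde\alpha\neq\alpha\qquad(\pi\in\cP_\alpha),\\
\cP_\alpha=\emptyset\ \text{ if }\omega_\alpha=0,\qquad\sum_{\pi\in\cP_\alpha}w_\pi=1\ \text{ if }\omega_\alpha\neq0 .
\end{gathered}
\end{equation}
We write $c_\pi=c(\alpha;\pi)$ for $\pi\in\cP_\alpha$. For complex numbers $\chi=(\chi_\pi)$ we set
\[
\cD^\chi_\alpha[v](t)=\sum_{\pi\in\cP_\alpha}\chi_\pi\Big(-ic_\pi I_\pi[v](t)-i\omega_\alpha w_\pi\int_0^tv_\alpha\,\dif r\Big).
\]
For $\chi\equiv1$, this is the difference between the force exerted by the tuned pairs and the old rotation. General $\chi$ are needed to treat all regularizations of the nonlinearity. A pair is called \emph{free} if it is not tuned and $k_\pi\neq0$.

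The following proposition is proved in Section \ref{sec:it}.

\begin{proposition}\label{prop:it}
Let $(\Lambda,\omega)$ be a system with solution $u$, and let $p\geq4$, $T\geq1$, $\eta>0$. There exist a set $\Lambda'=\{k:0<|k|\leq R'\}\supsetneq\Lambda$ with $R'\in\mathbb N$, frames on $\Lambda'\setminus\Lambda$, and tuned pairs and weights satisfying \eqref{eq:tuned}, with the following property.

For every $\epsilon>0$ there is a system $(\Lambda',\omega')$, with $\omega'=0$ on the old modes, whose solution $u'$ satisfies
\begin{align}
\|\Pi_\Lambda(u'-u)\|_{p,T}&\leq\eta,\label{eq:i1}\\
\|\cD^\chi_\alpha[u']\|_{p,T}&\leq\eta&&\text{for old $\alpha$ and }\sup_\pi|\chi_\pi|\leq1,\label{eq:i2}\\
\|I_\pi[u']\|_{p,T}&\leq\epsilon&&\text{for free pairs $\pi\subset\cM(\Lambda')$ containing a new mode},\label{eq:i3}\\
\|u'_\beta\|_{q,T'}&\leq C_q\big(T'|k_\beta|^d\big)^{1/q}&&\text{for new $\beta$, }2\leq q\leq p,\ 1\leq T'\leq T.\label{eq:i4}
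\end{align}
The constant $C_q$ depends only on $q,d,\nu$.
\end{proposition}

It is important that $\epsilon$ may be chosen after $\Lambda'$. Iterating the proposition gives the following result.

\begin{theorem}\label{thm:limit}
Let $(\Lambda_0,\omega^0)$ be a system with solution $u^0$, and let $T_0\geq1$, $\eta_0\in(0,1)$. There are systems $(\Lambda_n,\omega^n)$ with solutions $u^n$, and a weak solution $u$ of \eqref{eq:main}, such that $u^n_\alpha\to u_\alpha$ in $\|\cdot\|_{p,T}$ for all $\alpha,p,T$, and
\begin{equation}\label{eq:shadow}
\|\Pi_{\Lambda_0}(u-u^0)\|_{4,T_0}\leq2\eta_0 .
\end{equation}
The law of $u(t)$ is $\mu$ for all $t$. We have $u\in L^p(\Omega;C([0,T];H^{-d/2-\kappa}))$ for all $p,T,\kappa$, and Theorem \ref{thm:main}(2) holds.
\end{theorem}

\begin{proof}
\emph{Step 1: the iteration.} Put $p_n=2^{n+2}$ and $T_n=T_0+n$. Given $(\Lambda_n,\omega^n)$ and $\eta_n$, apply Proposition \ref{prop:it} with $(p_n,T_n,\eta_n)$. It first provides $\Lambda_{n+1}$. Set
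\[
m_{n+1}=\#\cM(\Lambda_{n+1}),\qquad\epsilon_{n+1}=(2m_{n+1})^{-(n+1)},
\]
and let $\omega^{n+1}$ correspond to $\epsilon=\epsilon_{n+1}$. Note that
\begin{equation}\label{eq:sum}
\sum_{n\geq1}m_n^2\epsilon_n^\delta<\infty\qquad\text{for every }\delta>0.
\end{equation}

Next choose $\eta_{n+1}\leq\eta_n/2$ so small that the following holds. Whenever $v$ is a process with marginals $\mu$ and $\|\Pi_{\Lambda_{n+1}}(v-u^{n+1})\|_{p_{n+1},T_{n+1}}\leq2\eta_{n+1}$, we have
\begin{equation}\label{eq:transfer}
\|I_\pi[v]-I_\pi[u^{n+1}]\|_{p_n,T_n}\leq\epsilon_{n+1},\qquad\|\cD^\chi_\alpha[v]-\cD^\chi_\alpha[u^{n+1}]\|_{p_n,T_n}\leq1
\end{equation}
for all pairs $\pi\subset\cM(\Lambda_{n+1})$, all $\alpha\in\cM(\Lambda_n)$ and all $\sup|\chi_\pi|\leq1$. This is possible by H\"older's inequality, because $p_{n+1}=2p_n$ and only finitely many pairs are involved.

The sets $\Lambda_n$ exhaust $\Z^d_0$. By \eqref{eq:i1}, each $u^n_\alpha$ converges in every norm $\|\cdot\|_{p,T}$ to a continuous adapted process $u_\alpha$, and
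\[
\|\Pi_{\Lambda_n}(u-u^n)\|_{p_n,T_n}\leq2\eta_n .
\]
In particular $u(t)$ has law $\mu$, \eqref{eq:shadow} holds, and \eqref{eq:transfer} applies to $v=u$.

\emph{Step 2: bounds on the limit.} The \emph{generation} of a mode $\alpha$ is the least $n$ with $k_\alpha\in\Lambda_n$. The generation of a pair is the larger of the generations of its modes. If $\alpha$ has generation $n$, then $\omega^j_\alpha=0$ for all $j>n$. So $\alpha$ receives tuned pairs only in the step from $n$ to $n+1$. We denote them by $\cP_\alpha$ and put $\omega_\alpha=\omega^n_\alpha$. A pair is now called free if $k_\pi\neq0$ and it is not tuned in any step. We drop the argument $[u]$ from the notation.

Fix $p\geq2$ and $T\geq1$. By \eqref{eq:i3} and \eqref{eq:transfer},
\begin{equation}\label{eq:free}
\|I_\pi\|_{p,T}\leq2\epsilon_n\qquad\text{for free pairs of generation $n$, if $n$ is large.}
\end{equation}
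Similarly, \eqref{eq:i2}, \eqref{eq:transfer} and \eqref{eq:i4} give
\begin{equation}\label{eq:modes}
\|\cD^\chi_\alpha\|_{p,T}\leq C,\qquad\|u_\alpha\|_{p,T}\leq C|k_\alpha|^{d/p}
\end{equation}
for all $\alpha$ and all $\sup|\chi_\pi|\leq1$. The finitely many modes of low generation are absorbed in $C$, which depends on $p,T$ and the construction. Since $p$ is arbitrary, the second bound shows that $u\in L^p(\Omega;C([0,T];H^{-d/2-\kappa}))$ for every $\kappa>0$.

Let $0<a<a'<1$. The $C^{a'}([0,T])$ seminorm of $I_\pi$ is at most $\|u_\pi\|_{L^{1/(1-a')}(0,T)}$, whose moments are bounded uniformly in $\pi$. Interpolating with \eqref{eq:free} and using \eqref{eq:sum}, we obtain
\begin{equation}\label{eq:abs}
\sum_{\pi\text{ free}}\big\|\,\|I_\pi\|_{C^a([0,T])}\big\|_{L^p(\Omega)}\leq C+C\sum_{n\geq1}m_n^2\epsilon_n^{1-a/a'}<\infty .
\end{equation}
For each $k\neq0$, only finitely many tuned pairs have $k_\pi=k$. This proves Theorem \ref{thm:main}(2).

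\emph{Step 3: the equation.} For a bounded family $\chi=(\chi_\pi)$ we can now define
\[
\cN^\chi_\alpha=-i\sum_\pi\chi_\pi c(\alpha;\pi)I_\pi .
\]
Let $\cN_\alpha$ correspond to $\chi\equiv1$. If $n$ exceeds the generation of $\alpha$, then $\omega^n_\alpha=0$, and so
\[
u^n_\alpha(t)-u_\alpha(0)+\gamma_\alpha\int_0^tu^n_\alpha\,\dif r-\sqrt{2\gamma_\alpha}\,B_\alpha(t)=-i\sum_{\pi\subset\cM(\Lambda_n)}c(\alpha;\pi)I_\pi[u^n](t).
\]
By \eqref{eq:transfer}, for large $n$, replacing $u^n$ by $u$ on the right costs at most $2|k_\alpha|m_n^2\epsilon_n$ in $\|\cdot\|_{p,T}$. This tends to zero, and therefore
\begin{equation}\label{eq:modeeq}
u_\alpha(t)-u_\alpha(0)+\gamma_\alpha\int_0^tu_\alpha\,\dif r-\sqrt{2\gamma_\alpha}\,B_\alpha(t)=\cN_\alpha(t).
\end{equation}

\emph{Step 4: independence of the regularization.} Let $\sup|\chi_\pi|\leq1$. By \eqref{eq:tuned},
\begin{equation}\label{eq:split}
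\cN^\chi_\alpha=-i\sum_{\pi\text{ free}}\chi_\pi c(\alpha;\pi)I_\pi+\cD^\chi_\alpha+i\omega_\alpha\Big(\sum_{\pi\in\cP_\alpha}\chi_\pi w_\pi\Big)\int_0^\cdot u_\alpha\,\dif r .
\end{equation}
The first two terms on the right have norm at most $C|k_\alpha|$, by \eqref{eq:abs} and \eqref{eq:modes}. Moreover, \eqref{eq:modeeq} and \eqref{eq:modes} give $\|\cN_\alpha\|_{p,T}\leq C|k_\alpha|^d$. Taking $\chi\equiv1$ in \eqref{eq:split}, we deduce
\[
\Big\|\omega_\alpha\int_0^\cdot u_\alpha\,\dif r\Big\|_{p,T}\leq C|k_\alpha|^d .
\]
Returning to general $\chi$ in \eqref{eq:split}, we find
\begin{equation}\label{eq:poly}
\|\cN^\chi_\alpha\|_{p,T}\leq C|k_\alpha|^d\sup_\pi|\chi_\pi|,
\end{equation}
with $C$ independent of $\alpha$ and $\chi$.

For an approximate identity, the $\alpha$-coefficient of $\int_0^\cdot N(\chi_\eps u)\,\dif r$ is $\cN^\chi_\alpha$ with $\chi_{\{\beta,\beta'\}}=\chi_\eps(k_\beta)\chi_\eps(k_{\beta'})$. It converges to $\cN_\alpha$ in $\|\cdot\|_{p,T}$ by absolute convergence. By \eqref{eq:poly} and dominated convergence, $\int_0^\cdot N(\chi_\eps u)\,\dif r$ converges to $\cN$ in $L^p(\Omega;C([0,T];H^{-s}))$ for every $s>3d/2$. Together with \eqref{eq:modeeq}, this shows that $u$ is a weak solution.
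\end{proof}

\section{Detailed iteration -- proof of Proposition \ref{prop:it}}\label{sec:it}

The construction depends on two large parameters. The first, $K\geq1$, determines the tuned pairs and $\Lambda'$. The second, $\Theta\geq1$, is chosen last and sets the speed of the new rotation. Constants in $\lesssim$ may depend on $d,\nu,\Lambda,\omega,p,T$, but not on $K$, $\Theta$ or $\chi$. Constants in $O(\Theta^{-1})$ may depend on everything except $\Theta$ and $\chi$.

\subsection{Choice of the tuned pairs}
Go through the old modes $\alpha$ with $\omega_\alpha>0$ one at a time. For each of them apply Lemma \ref{lem:blocks} with $S=64K\omega_\alpha$, and with $R$ larger than the length of every wave vector in $\Lambda$ or used before. Let $\cP_\alpha$ be the resulting set of pairs. We write $\pi=\{\beta,\beta'\}$ with $k_\beta=l_\pi$ and $k_{\beta'}=k_\alpha-l_\pi$. Let $\cP_{\bar\alpha}$ consist of the conjugate pairs $\bar\pi=\{\bar\beta,\bar\beta'\}$.

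Each wave vector occurs in at most one tuned pair. We can therefore complete the vectors $e_\beta,e_{\beta'}$ to frames. Let $\Lambda'\supsetneq\Lambda$ be a punctured ball of integer radius containing all these wave vectors, and choose the remaining frames arbitrarily.

For $\omega_\alpha>0$ and $\pi\in\cP_\alpha$, define
\[
K_\alpha=\frac1{\omega_\alpha}\sum_{\tilde\pi\in\cP_\alpha}\frac{c_{\tilde\pi}^2}{|l_{\tilde\pi}|^d},\qquad\Omega_\pi=K_\alpha|l_\pi|^d,\qquad w_\pi=w_{\bar\pi}=\frac{c_\pi^2}{\omega_\alpha\Omega_\pi}.
\]
Then \eqref{eq:tuned} holds. Since $c_\pi\geq\frac18$, we have $K_\alpha\geq K$. Put also
\[
\Gamma_\pi=\gamma_\beta+\gamma_{\beta'},\qquad z_\pi=\frac{c_\pi}{\Gamma_\pi+i\Omega_\pi}.
\]
The assumptions $\theta\leq d/2$ and $d\geq2$ enter through the bound
\begin{equation}\label{eq:gamma}
\Gamma_\pi+|l_\pi|^2\lesssim|l_\pi|^d\leq K^{-1}\Omega_\pi .
\end{equation}
We have $\sum_{\pi\in\cP_\alpha}c_\pi^2/\Omega_\pi=\omega_\alpha$, and
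\[
|z_\pi c_\pi+i\omega_\alpha w_\pi|=c_\pi^2\,\Big|\frac1{\Gamma_\pi+i\Omega_\pi}-\frac1{i\Omega_\pi}\Big|\leq\frac{c_\pi^2\,\Gamma_\pi}{\Omega_\pi^2}.
\]
Hence \eqref{eq:gamma} yields
\begin{equation}\label{eq:z}
\sum_{\pi\in\cP_\alpha}|z_\pi c_\pi|\lesssim1,\qquad\sum_{\pi\in\cP_\alpha}|z_\pi|^2|l_\pi|^d\lesssim K^{-1},\qquad\sum_{\pi\in\cP_\alpha}|z_\pi c_\pi+i\omega_\alpha w_\pi|\lesssim K^{-1}.
\end{equation}

\subsection{Construction of $\omega'$}
Divide the new modes into classes. A tuned pair gives the class $\{\beta,\bar\beta,\beta',\bar\beta'\}$, and any other new mode gives the class $\{\beta,\bar\beta\}$. Assign to each class its own odd positive integer $j$. Define \emph{labels} by $\sigma_\beta=j$ and $\sigma_{\bar\beta}=-j$, and in the tuned case also by $\sigma_{\beta'}=-j$ and $\sigma_{\bar\beta'}=j$. Old modes have label $0$.

For $\omega_\alpha>0$ and $\pi=\{\beta,\beta'\}\in\cP_\alpha$, with $k_\beta=l_\pi$, set
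\[
\omega'_\beta=\Theta\sigma_\beta-\Omega_\pi,\qquad\omega'_{\bar\beta}=-\omega'_\beta .
\]
For every other mode $\zeta\in\cM(\Lambda')$ set $\omega'_\zeta=\Theta\sigma_\zeta$. Let $u'$ be the solution of $(\Lambda',\omega')$. By Lemma \ref{lem:sys}, $u'(t)$ has law $\mu$ for all $t$, $K$ and $\Theta$.

The label of a monomial in the variables $u_\zeta$, $\zeta\in\cM(\Lambda')$, is the sum of the labels of its factors. A polynomial is \emph{non-resonant} if all of its monomials have nonzero label.

\begin{lemma}\label{lem:avg}
If $F$ is a non-resonant polynomial independent of $\Theta$, then
\[
\Big\|\int_0^\cdot F(u')\,\dif r\Big\|_{2p,T}=O(\Theta^{-1}).
\]
\end{lemma}

\begin{proof}
We may assume that $F$ is a monomial with label $\sigma\neq0$. It\^o's formula gives
\[
i\Theta\sigma\int_0^tF(u')\,\dif r=F(u'(t))-F(u'(0))-\int_0^tG(u')\,\dif r-M(t).
\]
Here $M$ is a martingale whose bracket has density $G_1(u')$, and the polynomials $G,G_1$ do not depend on $\Theta$. By Lemma \ref{lem:sys}(3) and the Burkholder--Davis--Gundy inequality, the right side is bounded in $\|\cdot\|_{2p,T}$ uniformly in $\Theta$.
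\end{proof}

The resonances of the system are easy to list.

\begin{lemma}\label{lem:res}
(1) Suppose that a pair $\pi\subset\cM(\Lambda')$ contains a new mode, $k_\pi\neq0$, and $u_\pi$ has label $0$. Then $\pi$ is tuned.

(2) Let $\beta$ be new. If $\beta$ is in no tuned pair, then $N^{\Lambda'}(u)_\beta$ has no monomial with label $\sigma_\beta$. If $\pi=\{\beta,\beta'\}$ is tuned, the part of $N^{\Lambda'}(u)_\beta$ with label $\sigma_\beta$ is
\[
-i\sum_{\tilde\alpha:\ k_{\tilde\alpha}=k_\pi}c(\beta;\tilde\alpha,\bar\beta')\,u_{\tilde\alpha}\,\overline{u_{\beta'}} .
\]
\end{lemma}

\begin{proof}
In (1) both modes are new, with opposite labels, so they belong to the same class. They are not conjugate, because $k_\pi\neq0$. Hence they form a tuned pair.

In (2) the label $\sigma_\beta$ is odd. A quadratic monomial with this label therefore has one old factor and one new factor of label $\sigma_\beta$. The new factor is not $u_\beta$, since the old one would then have wave vector $0$. The only other possibility is $u_{\bar\beta'}$, where $\{\beta,\beta'\}$ is tuned. The old factor then has wave vector $k_\beta+k_{\beta'}$.
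\end{proof}

\subsection{Verification of \eqref{eq:i3} and \eqref{eq:i4}}
By Lemmas \ref{lem:avg} and \ref{lem:res}(1), the left side of \eqref{eq:i3} is $O(\Theta^{-1})$.

For a new mode $\beta$, the process $X=|u'_\beta|^2$ satisfies
\[
\dif X=\Big(2\operatorname{Re}\big(\overline{u'_\beta}\,N^{\Lambda'}(u')_\beta\big)+2\gamma_\beta(1-X)\Big)\dif t+\dif M,\qquad\dif\langle M\rangle=4\gamma_\beta X\,\dif t .
\]
By Lemma \ref{lem:res}(2), $\overline{u_\beta}\,N^{\Lambda'}(u)_\beta$ is the sum of a non-resonant polynomial and at most $d-1$ monomials with coefficients bounded by $2|k_\beta|$. Apply Lemma \ref{lem:max} with $\lambda=|k_\beta|^d$, taking for $Z$ the time integral of the non-resonant part. We obtain
\[
\|X\|_{q,T'}\leq C_q\big(T'|k_\beta|^d\big)^{1/q}+O(\Theta^{-1}),
\]
where the last term is uniform in $q\leq p$ and $T'\leq T$. This gives \eqref{eq:i4} for large $\Theta$.

\subsection{Verification of \eqref{eq:i2}}
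By conjugation we may assume $\omega_\alpha>0$. Let $\pi=\{\beta,\beta'\}\in\cP_\alpha$. Consider the polynomial
\[
N^{\Lambda'}(u)_\beta\,u_{\beta'}+u_\beta\,N^{\Lambda'}(u)_{\beta'}.
\]
By Lemma \ref{lem:res}(2), its part of label $0$ is
\[
-i\sum_{\tilde\alpha:\ k_{\tilde\alpha}=k_\alpha}u_{\tilde\alpha}\Big(c(\beta;\tilde\alpha,\bar\beta')|u_{\beta'}|^2+c(\beta';\tilde\alpha,\bar\beta)|u_\beta|^2\Big).
\]
By \eqref{eq:triad} and \eqref{eq:tuned}, this equals $-ic_\pi u_\alpha+D_\pi(u)$, where
\[
D_\pi(u)=-i\sum_{\tilde\alpha:\ k_{\tilde\alpha}=k_\alpha}u_{\tilde\alpha}\Big(c(\beta;\tilde\alpha,\bar\beta')\big(|u_{\beta'}|^2-1\big)+c(\beta';\tilde\alpha,\bar\beta)\big(|u_\beta|^2-1\big)\Big).
\]
Let $F_\pi$ be the remaining, non-resonant part. We have $\omega'_\beta+\omega'_{\beta'}=-\Omega_\pi$, and $B_\beta$, $B_{\beta'}$ are independent. It\^o's formula therefore gives
\begin{equation}\label{eq:ito}
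\dif u'_\pi=\Big(-(\Gamma_\pi+i\Omega_\pi)u'_\pi-ic_\pi u'_\alpha+D_\pi(u')+F_\pi(u')\Big)\dif t+\dif M_\pi,
\end{equation}
where
\[
\dif M_\pi=\sqrt{2\gamma_\beta}\,u'_{\beta'}\,\dif B_\beta+\sqrt{2\gamma_{\beta'}}\,u'_\beta\,\dif B_{\beta'}.
\]
Multiply \eqref{eq:ito} by $i\chi_\pi z_\pi$, integrate in time and sum over $\pi\in\cP_\alpha$. With $Q=\sum_\pi\chi_\pi z_\pi u'_\pi$, we get
\begin{equation}\label{eq:D}
\begin{aligned}
\cD^\chi_\alpha[u'](t)={}&-\sum_\pi\chi_\pi(z_\pi c_\pi+i\omega_\alpha w_\pi)\int_0^tu'_\alpha\,\dif r-i\int_0^t\sum_\pi\chi_\pi z_\pi D_\pi(u')\,\dif r\\
&-i\sum_\pi\chi_\pi z_\pi M_\pi(t)-i\sum_\pi\chi_\pi z_\pi\int_0^tF_\pi(u')\,\dif r+i\big(Q(t)-Q(0)\big).
\end{aligned}
\end{equation}
We estimate the five terms in $\|\cdot\|_{2p,T}$.

The first term is $\lesssim K^{-1}$ by \eqref{eq:z}.

For the second term, note that different tuned pairs in $\cP_\alpha$ involve independent variables under $\mu$, which are also independent of the old modes. So the $D_\pi$ are orthogonal in $L^2(\mu)$, and $\|D_\pi\|_{L^2(\mu)}\lesssim|l_\pi|$ by \eqref{eq:N}. Using \eqref{eq:hyper}, \eqref{eq:gamma} and \eqref{eq:z}, we find
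\begin{equation}\label{eq:Dpi}
\Big\|\sum_\pi\chi_\pi z_\pi D_\pi\Big\|_{L^{2p}(\mu)}\lesssim\Big(\sum_\pi|z_\pi|^2|l_\pi|^2\Big)^{1/2}\lesssim K^{-1/2}.
\end{equation}
As $u'(r)$ has law $\mu$, the second term is $\lesssim K^{-1/2}$.

The martingales $M_\pi$ are driven by independent Brownian motions. The bracket of $\sum_\pi\chi_\pi z_\pi M_\pi$ thus has a density $g^2$ with
\begin{equation}\label{eq:g}
g^2=2\sum_\pi|\chi_\pi z_\pi|^2\big(\gamma_\beta|u'_{\beta'}|^2+\gamma_{\beta'}|u'_\beta|^2\big),\qquad\|g(t)\|_{L^{2p}(\Omega)}^2\lesssim\sum_\pi|z_\pi|^2\Gamma_\pi\lesssim K^{-1}.
\end{equation}
By the Burkholder--Davis--Gundy inequality, the third term is $\lesssim K^{-1/2}$.

The fourth term is $O(\Theta^{-1})$ by Lemma \ref{lem:avg}.

For the last term, write $Q=\sum_LQ_L$. Here $L$ runs over the powers of $2$, and $Q_L$ contains the pairs with $L\leq|l_\pi|<2L$. The $u_\pi$ are orthonormal in $L^2(\mu)$, so \eqref{eq:hyper} and \eqref{eq:z} give
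\[
\|Q_L(t)\|_{L^{2p}(\Omega)}\lesssim(KL^d)^{-1/2}.
\]
By \eqref{eq:ito}, the drift of $Q_L$ is a non-resonant part plus
\[
f_L=\sum_{L\leq|l_\pi|<2L}\chi_\pi\big(-c_\pi u'_\pi-iz_\pi c_\pi u'_\alpha+z_\pi D_\pi(u')\big).
\]
This sum has $\lesssim L^d$ terms, and $|c_\pi|\leq2|k_\alpha|\lesssim1$. Hence $\|f_L(t)\|_{L^{2p}(\Omega)}\lesssim L^{d/2}$, by orthogonality, \eqref{eq:z} and \eqref{eq:Dpi}. The martingale part of $Q_L$ obeys \eqref{eq:g}. We may thus apply Lemma \ref{lem:max} with $\lambda=KL^d$ and with $a$ a constant multiple of $(KL^d)^{-1/2}$. It gives
\[
\|Q_L\|_{2p,T}\lesssim(KL^d)^{\frac1{2p}-\frac12}+O(\Theta^{-1})\leq(KL^d)^{-1/4}+O(\Theta^{-1}).
\]
The number of nonzero $Q_L$ does not depend on $\Theta$. Summing over $L$ and collecting the five terms, we conclude that
\begin{equation}\label{eq:Dfinal}
\|\cD^\chi_\alpha[u']\|_{2p,T}\lesssim K^{-1/4}+O(\Theta^{-1})\qquad\text{whenever }\sup_\pi|\chi_\pi|\leq1 .
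\end{equation}

\subsection{Verification of \eqref{eq:i1}}
For an old mode $\alpha$, Lemma \ref{lem:res}(1) and \eqref{eq:tuned} show that
\[
N^{\Lambda'}(u)_\alpha=N^\Lambda(u)_\alpha-i\sum_{\pi\in\cP_\alpha}c_\pi u_\pi+F_\alpha(u),
\]
where $F_\alpha$ is non-resonant. Recall that $\omega'_\alpha=0$. Thus $Y=\Pi_\Lambda u'$ satisfies the hypotheses of Lemma \ref{lem:stab} for the \emph{old} system $(\Lambda,\omega)$, with
\[
\cE_\alpha=\cD^1_\alpha[u']+\int_0^\cdot F_\alpha(u')\,\dif r .
\]
Here $\cD^1_\alpha$ corresponds to $\chi\equiv1$. By Lemma \ref{lem:stab}, Lemma \ref{lem:avg} and \eqref{eq:Dfinal},
\begin{equation}\label{eq:close}
\|\Pi_\Lambda(u'-u)\|_{p,T}\lesssim K^{-1/4}+O(\Theta^{-1}).
\end{equation}

Now choose $K$ so large that the terms in $K^{-1/4}$ contribute at most $\eta/2$ to \eqref{eq:Dfinal} and \eqref{eq:close}. This fixes $\Lambda'$, the frames, the tuned pairs and the weights. Given $\epsilon>0$, choose $\Theta$ so large that \eqref{eq:i1}--\eqref{eq:i4} all hold. This proves Proposition \ref{prop:it}.\qed

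\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $u$ be any solution given by Theorem \ref{thm:limit}, with approximations $u^n$. Part (2) has already been proved. Fix $s>d/2$. The variables $u^n(t)$ and $u(t)$ all have law $\mu$, and the convergence holds mode by mode. Hence $u^n(t)\to u(t)$ in $L^2(\Omega;H^{-s})$.

\emph{Flow property and stationarity.} Write $u^n(t)=\Phi^n_t(u_0,B)$, and let $\mathbb W$ be the law of $B$. The maps $\Phi^n_t$ converge in $\mu\otimes\mathbb W$-measure to a map $\Phi_t$ with $u(t)=\Phi_t(u_0,B)$. This map depends only on $u_0$ and $B|_{[0,t]}$, and only on $u_0$ if $\nu=0$.

The variables $Z_n=(u^n(r),S_rB)$ and $Z=(u(r),S_rB)$ all have law $\mu\otimes\mathbb W$, and $Z_n\to Z$ in probability. Therefore $\Phi^n_t(Z_n)-\Phi_t(Z_n)\to0$ in probability. Lusin's theorem gives $\Phi_t(Z_n)\to\Phi_t(Z)$ in probability. Passing to the limit in $u^n(r+t)=\Phi^n_t(Z_n)$, we obtain $u(r+t)=\Phi_t(Z)$.

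This identity gives the Markov property, with $P_tf(x)=\E f(\Phi_t(x,B))$. It also gives the shift invariance in (1). The moment bound in (1) then follows from Theorem \ref{thm:limit}.

\emph{Mixing.} Let $P^n_t$ be the semigroup of the $n$-th system. For bounded continuous $f$ on $H^{-s}$,
\[
\|P^n_tf-P_tf\|_{L^2(\mu)}\leq\|f(u^n(t))-f(u(t))\|_{L^2(\Omega)}\to0 .
\]
So the $L^2$ estimate of Lemma \ref{lem:sys}(1) passes to $P_t$. It extends to all $f\in L^2(\mu)$ by density. This completes the proof of (3).

\emph{Time reversal.} Put $v(t)=-u(T-t)$ and $v^n(t)=-u^n(T-t)$. Since $N$ is even, the nonlinear term of $v$ in the sense of Definition \ref{def:sol}(1) exists and equals $\cN(T)-\cN(T-t)$. It is adapted to the filtration of $v$. Define
\[
M(t)=v(t)-v(0)+\nu\int_0^tAv\,\dif r-\big(\cN(T)-\cN(T-t)\big).
\]
If $\nu=0$, then $M=0$ by \eqref{eq:modeeq}.

Suppose that $\nu>0$. By Lemma \ref{lem:sys}(2), the process
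\[
M^n(t)=v^n(t)-v^n(0)-\int_0^t\big(N^{\Lambda_n}(v^n)-J_{\omega^n}v^n-\nu Av^n\big)\dif r
\]
is $\sqrt{2\nu}A^{1/2}$ times a cylindrical Wiener process in the filtration of $v^n$. By Step 3 in the proof of Theorem \ref{thm:limit}, $M^n_\alpha\to M_\alpha$ uniformly in probability for each $\alpha$.

Let $\varphi\in H$ be a trigonometric polynomial and $0\leq r\leq t\leq T$. Let $G$ be a bounded continuous function of finitely many modes at finitely many times in $[0,r]$. Then
\[
\E\big[e^{i\langle M^n(t)-M^n(r),\varphi\rangle}G(v^n)\big]=e^{-\nu(t-r)\|A^{1/2}\varphi\|_{L^2}^2}\,\E\,G(v^n).
\]
This identity passes to the limit. Hence $M$ is $\sqrt{2\nu}A^{1/2}$ times a cylindrical Wiener process in the filtration of $v$, which proves (4).

\emph{Non-uniqueness.} Take $\Lambda_0=\{\pm k\}$ with $|k|=1$, so that $N^{\Lambda_0}=0$. Fix a mode $\alpha$ with $k_\alpha=k$, and let $\omega^0_\alpha=\lambda\in\R$. Then
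\[
\E\big[u^0_\alpha(1)\,\overline{u_\alpha(0)}\big]=e^{i\lambda-\nu}.
\]
By \eqref{eq:shadow}, the corresponding solution satisfies
\[
\Big|\E\big[u_\alpha(1)\,\overline{u_\alpha(0)}\big]-e^{i\lambda-\nu}\Big|\leq2\eta_0 .
\]
Both $\lambda$ and $\eta_0$ are arbitrary. So this correlation takes infinitely many values on our family of solutions, and there are infinitely many different laws. Theorem \ref{thm:main} is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor:data}]
By the Cameron--Martin theorem, the law of $v_0+u_0$ is absolutely continuous with respect to $\mu$, with relative entropy $\frac12\|v_0\|_{L^2}^2$. Almost sure identities and convergence in probability survive an absolutely continuous change of measure. Hence $v$ is a weak solution, and $\Phi^n_t(v_0+u_0,B)\to v(t)$ in probability. The entropy bound follows from Lemma \ref{lem:sys}(1) and lower semicontinuity.
\end{proof}

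\appendix

\section{The building blocks}

\begin{lemma}\label{lem:blocks}
Let $\alpha=(k,e)$ be a mode and let $R,S>0$. There are a finite set $\mathcal L\subset\Z^d_0$ and unit vectors $a_l\perp l$ and $a'_l\perp k-l$, for $l\in\mathcal L$, with the following properties.

(1) The vectors $\pm l$ and $\pm(k-l)$, $l\in\mathcal L$, are all distinct and have length greater than $R$. Moreover, $|k-l|\leq2|l|$.

(2) The pair $\pi=\{(l,a_l),(k-l,a'_l)\}$ satisfies $c(\alpha;\pi)\geq|k|/8$. It also satisfies $c((k,\tilde e);\pi)=0$ whenever $\tilde e$ is orthogonal to $k$ and $e$.

(3) $\sum_{l\in\mathcal L}|l|^{-d}\geq S$.
\end{lemma}

\begin{proof}
Let $f=k/|k|$. For $l\in\Z^d$ write $l_1=l\cdot f$ and $l_2=l\cdot e$, and use the same notation for $m=k-l$. Consider the $l$ with
\[
l_1\geq|l|/2,\qquad l_2\geq|l|/2,\qquad|l|\geq\max(4|k|,2R).
\]
They include all large lattice points in an open cone around $f+e$. So the sum of $|l|^{-d}$ over them diverges. Split them according to the parity of $\lfloor l_1/|k|\rfloor$. The sum diverges over one of the two classes, and we let $\mathcal L$ be a finite subset of that class satisfying (3).

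We have $\frac34|l|\leq|m|\leq2|l|$, which gives the length bounds. The vectors $l$ and $l-k$ have positive $e$-component, so they differ from the negative of any such vector. Adding $k$ changes the parity class, so no two elements of $\mathcal L$ differ by $k$. This proves (1).

Now set
\[
a_l=\frac{l_2f-l_1e}{(l_1^2+l_2^2)^{1/2}},\qquad a'_l=\frac{m_2f-m_1e}{(m_1^2+m_2^2)^{1/2}}.
\]
These are unit vectors orthogonal to $l$ and $m$, respectively. They lie in the span of $k$ and $e$, which gives the second claim in (2). Finally, $m_1=|k|-l_1$ and $m_2=-l_2$, so
\[
c(\alpha;\pi)=\frac{|k|\,l_2\,(2l_1-|k|)}{(l_1^2+l_2^2)^{1/2}(m_1^2+m_2^2)^{1/2}}\geq\frac{|k|\,(|l|/2)^2}{2|l|^2}=\frac{|k|}8 .\qedhere
\]
\end{proof}

\section{A maximal inequality}

\begin{lemma}\label{lem:max}
Let $q\geq2$, $T\geq1$, $\lambda\geq1$ and $a>0$. Suppose that
\[
X(t)=X(0)+\int_0^tf\,\dif r+M(t)+Z(t),
\]
where $Z$ is continuous and $M$ is a continuous real or complex martingale whose bracket has density $g^2$. Assume that, for all $t\leq T$,
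\[
\|X(t)\|_{L^q(\Omega)}\leq a,\qquad\|f(t)\|_{L^q(\Omega)}\leq a\lambda,\qquad\|g(t)\|_{L^q(\Omega)}\leq a\lambda^{1/2}.
\]
Then $\|X\|_{q,T}\leq C_q(T\lambda)^{1/q}a+2\|Z\|_{q,T}$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into at most $2T\lambda$ intervals $[t_j,t_{j+1}]$ of length at most $1/\lambda$. Put
\[
Y_j=|X(t_j)|+\int_{t_j}^{t_{j+1}}|f|\,\dif r+\sup_{t\in[t_j,t_{j+1}]}|M(t)-M(t_j)| .
\]
The Minkowski and Burkholder--Davis--Gundy inequalities give $\|Y_j\|_{L^q(\Omega)}\leq C_qa$. The claim follows from
\[
\sup_{t\leq T}|X(t)|\leq\Big(\sum_jY_j^q\Big)^{1/q}+2\sup_{t\leq T}|Z(t)| .\qedhere
\]
\end{proof}

\begin{thebibliography}{BGME22}

\bibitem[ABGN25]{ABGN25} E.~Ashkarian, A.~Bhargava, N.~Gismondi, M.~Novack, Intermittent singular solutions of the stationary 2D Navier--Stokes equations in sharp Sobolev spaces, preprint, 2025.

\bibitem[AC90]{AC90} S.~Albeverio, A.~B.~Cruzeiro, Global flows with invariant (Gibbs) measures for Euler and Navier--Stokes two dimensional fluids, \emph{Comm. Math. Phys.} 129 (1990).

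\bibitem[AS05]{AS05} A.~Agrachev, A.~Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005).

\bibitem[BGME22]{BGME22} D.~Bandak, N.~Goldenfeld, A.~Mailybaev, G.~Eyink, Dissipation-range fluid turbulence and thermal noise, \emph{Phys. Rev. E} 105 (2022).

\bibitem[BV19]{BV19} T.~Buckmaster, V.~Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).

\bibitem[CGT24]{CGT24} G.~Cannizzaro, M.~Gubinelli, F.~Toninelli, Gaussian fluctuations for the stochastic Burgers equation in dimension $d\geq2$, \emph{Comm. Math. Phys.} 405 (2024).

\bibitem[Chr05]{Chr05} M.~Christ, Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation, preprint, 2005.

\bibitem[CK24]{CK24} G.~Cannizzaro, J.~Kiedrowski, Stationary stochastic Navier--Stokes on the plane at and above criticality, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).

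\bibitem[DLS09]{DLS09} C.~De Lellis, L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009).

\bibitem[DPD02]{DPD02} G.~Da Prato, A.~Debussche, Two-dimensional Navier--Stokes equations driven by a space-time white noise, \emph{J. Funct. Anal.} 196 (2002).

\bibitem[DY26]{DY26} H.~Dong, K.~Yamazaki, Remarks on the convex integration technique applied to singular stochastic partial differential equations, arXiv:2601.09990.

\bibitem[Fla18]{Fla18} F.~Flandoli, Weak vorticity formulation of 2D Euler equations with white noise initial condition, \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem[GIP15]{GIP15} M.~Gubinelli, P.~Imkeller, N.~Perkowski, Paracontrolled distributions and singular PDEs, \emph{Forum Math. Pi} 3 (2015).

\bibitem[GJ13]{GJ13} M.~Gubinelli, M.~Jara, Regularization by noise and stochastic Burgers equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

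\bibitem[GJ14]{GJ14} P.~Gon\c calves, M.~Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem[GP18]{GP18} M.~Gubinelli, N.~Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem[GT20]{GT20} M.~Gubinelli, M.~Turra, Hyperviscous stochastic Navier--Stokes equations with white noise invariant measure, \emph{Stoch. Dyn.} 20 (2020).

\bibitem[Hai14]{Hai14} M.~Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014).

\bibitem[HLZZ23]{HLZZ23} M.~Hofmanov\'a, X.~Luo, R.~Zhu, X.~Zhu, Surface quasi-geostrophic equation perturbed by derivatives of space-time white noise, arXiv:2308.14358.

\bibitem[HZZ23]{HZZ23} M.~Hofmanov\'a, R.~Zhu, X.~Zhu, Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise, \emph{Arch. Ration. Mech. Anal.} 247 (2023).

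\bibitem[Jan97]{Jan97} S.~Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem[JP24]{JP24} R.~Jin, N.~Perkowski, Fractional stochastic Landau--Lifshitz Navier--Stokes equations in dimension $d\geq3$: existence and (non-)triviality, preprint, 2024.

\bibitem[KRYZ25]{KRYZ25} S.~Kotitsas, M.~Romito, Z.~Yang, X.~Zhu, Gaussian fluctuations for the stochastic Landau--Lifshitz Navier--Stokes equation in dimension $d\geq2$, preprint, 2025.

\bibitem[Lee52]{Lee52} T.~D.~Lee, On some statistical properties of hydrodynamical and magneto-hydrodynamical fields, \emph{Quart. Appl. Math.} 10 (1952).

\bibitem[LL59]{LL59} L.~D.~Landau, E.~M.~Lifshitz, \emph{Fluid Mechanics}, Pergamon Press, 1959.

\bibitem[LZ24]{LZ24} H.~L\"u, X.~Zhu, Non-unique ergodicity for the 2D stochastic Navier--Stokes equations with derivative of space-time white noise, arXiv preprint, 2024.

\bibitem[Shn97]{Shn97} A.~Shnirelman, On the nonuniqueness of weak solution of the Euler equation, \emph{Comm. Pure Appl. Math.} 50 (1997).

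\end{thebibliography}

\end{document}
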